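# Zariski density of rational curves in the general quintic and in the Dwork pencil

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that rigid rational curves are Zariski dense in every quintic threefold belonging to a nonempty Zariski open subset of $\mathbb P^{125}$. We also prove that every member of the Dwork pencil contains one-parameter families of rational curves of arbitrarily large degree, whose union is Zariski dense.

## Introduction

### 0.1. Rational curves in the general quintic

Call a rational curve in a quintic threefold $X$ *rigid* if it is the image of an unramified map $\mathbb P^1\to X$ with normal bundle $\mathcal O(-1)^{\oplus2}$. The image may be singular. There are finitely many rigid curves of each degree.

**Theorem A.** *There is a nonempty Zariski open subset $U\subset\mathbb P^{125}$, defined over $\mathbb Q$, such that for every $X\in U(\mathbb C)$ the union of the rigid rational curves of $X$ is Zariski dense in $X$.*

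In particular, every $X\in U(\mathbb C)$ contains rigid rational curves of arbitrarily large degree. Since a single open set serves for all degrees, the theorem applies to quintics over number fields. It covers a set of density one among the quintics over $\mathbb Q$, and all but finitely many members of any pencil meeting $U$.

### 0.2. Rational curves in the Dwork pencil

The set $U$ is not explicit. Our second result treats the quintics
$$X_t:\quad x_0^5+x_1^5+x_2^5+x_3^5+x_4^5-5t\,x_0x_1x_2x_3x_4=0 .$$

**Theorem B.** *For every $t\in\mathbb C$ and every positive $d\equiv2\pmod4$, the quintic $X_t$ contains a one-parameter family of irreducible rational curves of degree $d$. The Fermat quintic $X_0$ contains such a family for every even $d$. For each $t$ the union of these curves is Zariski dense, so $X_t$ contains infinitely many uniruled surfaces.*

We do not prove density for every smooth quintic, and neither theorem decides Clemens' finiteness conjecture.

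### 0.3. History of the problem

Clemens [Cl] constructed infinitely many rigid rational curves in a very general quintic, and Katz [Ka] obtained one in each degree. Their argument deforms curves out of a nodal quintic containing a K3 surface. It gives a Zariski open set for each degree separately, and a countable intersection of such sets need not contain any point over $\overline{\mathbb Q}$. Zariski density of rational curves is expected for all Calabi–Yau threefolds. It implies that Lang's special set [La] is the whole variety, and it appears as a hypothesis in [BC].

For K3 surfaces, the restriction to very general members was removed by Bogomolov–Hassett–Tschinkel [BHT], Li–Liedtke [LL] and Chen–Gounelas–Liedtke [CGL]. Their method is to find new rigid stable maps modulo $p$ and lift them. It rests on jumps of the Picard number, which do not occur for smooth quintics.

Albano and Katz [AK1, AK2], using lines found by van Geemen, showed that lines move in every member of the Dwork pencil. Mustață [M1] determined their Hilbert scheme, and [CDGS] parametrized it. Families of conics were found by Xu, Testa and Heath-Brown; see [M2] and [W]. The question of what happens in higher degree is raised in both [M1] and [M2].

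### 0.4. Method of proof

A general quintic has plane sections with six nodes (Vainsencher [Va]). Chains of copies of the normalization of such a section are stable maps of unbounded degree. Chains of this kind were used by Bryan–Katz–Leung [BKL] to compute multiple cover contributions.

We study one sequence of chains $\varphi_k$. The chain $\varphi_k$ has a first-order deformation exactly when $k$ equals a certain element $k_0$ of the ground field. The second-order obstruction is then an element $\gamma$ that does not depend on $k$ or on the characteristic. Now take an integer $k\ne k_0$ with $k\equiv k_0\pmod p$. The chain is a simple point of the moduli space in characteristic zero, and an isolated double point modulo $p$. A second stable map must therefore specialize to it, and this is a new rigid curve. The use of reduction and lifting comes from [BHT, LL]; the double point takes the place of the Picard jump.

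Theorem B is proved by smoothing trees of lines that are invariant under a reflection. That an involution can make rational curves move is known from double octics [Vo] and from the conics above. For a single line, the function we use comes from the local potential of [M1, §2].

### 0.5. Notations

Let $\varphi:C\to\mathbb P^n$ be an unramified map of degree $d$ from a nodal curve of arithmetic genus $0$. We write $L=\varphi^*\mathcal O(1)$. The normal bundle $N$ is the dual of $\ker(\varphi^*\Omega_{\mathbb P^n}\to\Omega_C)$. We use the following standard facts [FP, Il], which also hold in mixed characteristic.

* The deformation space of $(C,\varphi)$ is smooth, with tangent space $H^0(N)$. Its dimension is $5d+1$ for $n=4$ and $4d$ for $n=3$.
* If $O$ is $C$ or an affine open subset of $C$, every first-order deformation of $\varphi|_O$ extends to second order. The extensions form a torsor under $H^0(O,N)$, compatibly with restriction and base change.
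* The maps into a quintic $\{F=0\}$ containing $\varphi(C)$ are the zeros of a section of a vector bundle with fibre $H^0(L^5)$, of rank $5d+1$. Its derivative is induced by $dF:N\to L^5$.

### 0.6. Contents

Sections 1–3 study the chains, Section 4 proves Theorem A, and Section 5 proves Theorem B.

## 1. Chains over a six-nodal plane section

**Notation.** Take coordinates $x=(x_0,x_1,x_2)$, $y=(y_1,y_2)$ on $\mathbb P^4$, let $\Pi=\{y=0\}$, and write
$$F=f(x)+A(x)\cdot y+(\text{terms of order}\ge2\text{ in }y).$$
Assume that $\Gamma=\{f=0\}\subset\Pi$ is irreducible, with six nodes $P_1,\dots,P_6$ and normalization $\nu:\mathbb P^1\to\Gamma$. Let $a_m,b_m$ be the points over $P_m$, and let $\Sigma$ be the set of these twelve points. Put $\sigma_{a_m}=-1$ and $\sigma_{b_m}=1$. We fix a vector representing each $P_m$, which trivializes $L$ at $a_m$ and $b_m$.

By Bézout's theorem no three nodes are collinear, and no conic contains all six. Hence forms of any degree at least $3$ take arbitrary values at the nodes.

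Adjunction gives an isomorphism $\theta:L^2\to\omega_{\mathbb P^1}(\Sigma)$ such that
$$\operatorname{Res}_z\theta(h)=\sigma_z e_m h(z)\qquad(z=a_m,b_m),$$
with constants $e_m\neq0$.

Let $\alpha_m(y)=A(P_m)\cdot y$. For $Y$ in the twelve-dimensional space $V=H^0(\mathbb P^1,L)^{\oplus2}$ and $z$ over $P_m$, put $\alpha_z(Y)=\alpha_m(Y(z))$. We call $\Gamma$ *nondegenerate* if the twelve forms $\alpha_z$ are a basis of $V^\vee$. Assume this, and let $(s_z)$ be the dual basis.

Choose linear forms $\beta_m$ with $\alpha_m\wedge\beta_m=e_m\,y_1\wedge y_2$, and define $\beta_z(Y)=\beta_m(Y(z))$. Then
$$\operatorname{Res}_z\theta(Y\wedge Y')=\sigma_z\bigl(\alpha_z(Y)\beta_z(Y')-\beta_z(Y)\alpha_z(Y')\bigr).\tag{1.1}$$
Set
$$M_{zw}=\sigma_w\beta_w(s_z),\qquad g_m=M_{a_mb_m},\qquad c=M_{a_1b_2},$$
$$\Delta=c^2-2g_1g_2,\qquad k_0=2g_1g_2/\Delta\quad(\text{if }\Delta\ne0).$$
These last four quantities do not depend on the choice of the $\beta_m$.

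**Lemma 1.1.** *The matrix $M$ is symmetric, and $M_{a_ma_m}+M_{b_mb_m}=-2g_m$.*

*Proof.* Symmetry is the residue theorem for $\theta(s_z\wedge s_w)$. The pairs of linear forms in $x$ make up a six-dimensional subspace of $V$ on which $\alpha_{a_m}=\alpha_{b_m}$ for all $m$. By nondegeneracy this subspace has basis $s_{a_m}+s_{b_m}$. So $\beta_{a_m}$ and $\beta_{b_m}$ agree on $s_{a_m}+s_{b_m}$, which is the second assertion. ∎

Let $k\geq2$, and take copies $C_1,\dots,C_{k+2}$ of $\mathbb P^1$. Mark a left point $l_j$ and a right point $r_j$ on $C_j$:
$$(l_j,r_j)=(a_1,b_1)\ \ (j\le k),\qquad (l_{k+1},r_{k+1})=(a_1,b_2),\qquad(l_{k+2},r_{k+2})=(a_2,b_2).$$
For $1\le j\le k+1$, glue $r_j$ to $l_{j+1}$, and call the resulting point the $j$-th node. We obtain a chain $C$ and an unramified map $\varphi_k:C\to\Gamma$ that equals $\nu$ on each component.

Let $Z$ be the set of smooth points of $C$ lying over nodes of $\Gamma$. It contains $l_1$ and $r_{k+2}$. The maps $\theta$ glue to an isomorphism $L^2\cong\omega_C(Z)$.

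We have $N=N_{C/\Pi}\oplus L^{\oplus2}$ and $dF(n,Y)=df(n)+A\cdot Y$. The map $df:N_{C/\Pi}\to L^5$ has simple zeros at $Z$. It has no other zeros, since $C\to\Gamma$ is étale elsewhere. Therefore
$$\ker\bigl(dF:H^0(N)\to H^0(L^5)\bigr)\cong\{Y\in H^0(C,L)^{\oplus2}:\ \alpha_z(Y)=0\text{ for all }z\in Z\}.\tag{1.2}$$
The same argument with $C=\mathbb P^1$ shows that $\nu$ has no first-order deformation in $X=\{F=0\}$.

Let $Y$ belong to (1.2). Write $Y_j=Y|_{C_j}$, and let $\tau_j$ be the value of $A\cdot Y$ at the $j$-th node, with $\tau_0=\tau_{k+2}=0$. Then $Y_j=\tau_{j-1}s_{l_j}+\tau_js_{r_j}$. The only remaining condition is that the values of $\beta$ agree at each node. By Lemma 1.1 this reads
$$\begin{aligned}
g_1(\tau_{j-1}-2\tau_j+\tau_{j+1})&=0\qquad(1\le j\le k-1),\\
g_1(\tau_{k-1}-2\tau_k)+c\,\tau_{k+1}&=0,\\
c\,\tau_k-2g_2\tau_{k+1}&=0 .
\end{aligned}$$
Suppose $g_1c\Delta\ne0$. Up to a scalar, the first two lines give $\tau_j=cj$ for $j\le k$ and $\tau_{k+1}=g_1(k+1)$. The last line then becomes $\Delta(k-k_0)=0$.

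Near a node of $\Gamma$ we can write $f=\xi\xi'$ in formal coordinates. To first order, the equation $F=0$ then reads $\xi\xi'=-\epsilon A\cdot Y$. So the $j$-th node is smoothed to first order exactly when $\tau_j\neq0$. We have proved the following, over any field.

**Proposition 1.2.** *Suppose that $\Gamma$ is nondegenerate and $g_1c\Delta\neq0$. If $k\ne k_0$ in the ground field, then $\varphi_k$ has no nonzero first-order deformation in $X$. If $k=k_0$, its first-order deformations are the multiples of the one given by*
$$\begin{aligned}
Y_j&=c\bigl((j-1)s_{a_1}+js_{b_1}\bigr)\qquad(j\le k),\\
Y_{k+1}&=ck_0s_{a_1}+g_1(k_0+1)s_{b_2},\\
Y_{k+2}&=g_1(k_0+1)s_{a_2}.
\end{aligned}\tag{1.3}$$
*This deformation smooths the $j$-th node, for $j\le k$, if and only if $j\ne0$ in the field. It smooths the last node if and only if $k_0+1\neq0$.*

## 2. The second-order obstruction

Suppose $k=k_0$ in the ground field, and let $Y$ be as in (1.3). For $h\in H^0(C,L^5)$ put
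$$\eta(h)=\sum_{z\in Z}\sigma_z\beta_z(Y)\,h(z).$$
If $h=dF(n',Y')$, then $h(z)=\alpha_z(Y')$ for $z\in Z$. By (1.1), $\eta(h)$ is then minus the sum of the residues of $\theta(Y\wedge Y')$, which is zero. So $\eta$ vanishes on the image of $dF$.

Extend the deformation (1.3) to a second-order deformation $\tilde\varphi$ in $\mathbb P^4$, and write $F\circ\tilde\varphi=\epsilon^2h$. Another extension changes $h$ by an element of the image of $dF$. Thus $\eta(h)$ is well defined. *If $\eta(h)\ne0$, the deformation does not extend to second order in $X$.*

**Notation.** Let $\psi(Y)=\beta_{b_3}(Y)^3-\beta_{a_3}(Y)^3$ for $Y\in V$. In characteristic zero, let $\Psi(T)$ be the polynomial whose value at each integer $k\geq0$ is
$$\sum_{j=1}^k\psi\bigl(c(j-1)s_{a_1}+cjs_{b_1}\bigr)+\psi\bigl(cks_{a_1}+g_1(k+1)s_{b_2}\bigr)+\psi\bigl(g_1(k+1)s_{a_2}\bigr).$$
Let $G=B(x)\beta_3(y)^2$, where $B$ is a cubic with value $1$ at $P_3$ and value $0$ at the other nodes. Adding a multiple of $G$ to $F$ changes nothing in Section 1.

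**Proposition 2.1.** *Let the data of Proposition 1.2 be defined over a field $K$ of characteristic zero. There are a finitely generated subring $R\subset K$, over which the data are defined, and an element $\gamma\in R$, with the following property. For every homomorphism from $R$ to a field, the hypotheses of Proposition 1.2 remain valid, and*
$$\eta(h)=\gamma$$
*for every integer $k\ge2$ that equals $k_0$ in that field.*

*For $F+\lambda G$ over $K(\lambda)$, one may take the element $\gamma+\lambda\Psi(k_0)$.*

*Proof.* We express $\eta(h)$ as a sum of local terms. Cover $C$ by the affine open sets
$$O_j=(C_j\setminus\{l_j\})\cup(C_{j+1}\setminus\{r_{j+1}\}),\qquad0\le j\le k+2,$$
where $C_0$ and $C_{k+3}$ are empty. Choose second-order extensions $\tilde\varphi_j$ in $\mathbb P^4$ over each $O_j$, and write $F\circ\tilde\varphi_j=\epsilon^2h_j$.

The difference $\tilde\varphi-\tilde\varphi_j$ is a section $(n'_j,Y'_j)$ of $N$ over $O_j$, and $h=h_j+dF(n'_j,Y'_j)$. Put $\omega_j=\theta(Y\wedge Y'_j)$. For $z\in Z\cap C_j$ set $j(z)=j$, except that $j(l_1)=0$. By (1.1),
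$$\eta(h)=\sum_{z\in Z}\sigma_z\beta_z(Y)h_{j(z)}(z)-\sum_{z\in Z}\operatorname{Res}_z\omega_{j(z)}.$$
Apply the residue theorem to $\omega_j$ on $C_j$, and sum over $j$. The two residues of $\omega_j$ at the $j$-th node are opposite, so $\eta(h)=\sum_{j=1}^{k+2}\Phi_j$, where
$$\Phi_j=\sum_{z\in Z\cap C_j}\sigma_z\beta_z(Y)h_{j(z)}(z)+\operatorname{Res}_{l_j}\theta\bigl(Y\wedge(Y'_j-Y'_{j-1})\bigr)\big|_{C_j}.\tag{2.1}$$
Here $Y'_j-Y'_{j-1}$ is a component of $\tilde\varphi_{j-1}-\tilde\varphi_j$. Hence $\Phi_j$ depends only on the two local extensions $\tilde\varphi_{j-1}$ and $\tilde\varphi_j$.

We now make the local choices once and for all. The curves $O_1,\dots,O_{k-1}$, with their maps to $\Gamma$, are copies of a single affine curve $O$ over $K$. Put $Y_T=c((T-1)s_{a_1}+Ts_{b_1})$. The pair $(Y_T,Y_{T+1})$ satisfies the gluing condition identically in $T$, so it defines a first-order deformation of $O$ over $K[T]$. Choose a second-order extension over $K[T]$, and let $\tilde\varphi_j$ be its specialization at $T=j$.

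The four remaining curves $O_0,O_k,O_{k+1},O_{k+2}$ do not depend on $k$. Their first-order deformations are defined over $K$ by (1.3), with $Y_k=Y_{k_0}$. Choose an extension of each over $K$.

With these choices, $\Phi_j=\Phi(j)$ for $2\le j\le k-1$, where $\Phi\in K[T]$ is a single polynomial. The other four terms are fixed elements of $K$; in computing $\Phi_k$ we specialize the extension over $O$ at $T=k_0-1$. Let $S\in K[T]$ satisfy $S(T+1)-S(T)=\Phi(T)$ and $S(2)=0$. Define $\gamma$ as the sum of $S(k_0)$ and those four terms.

Only finitely many choices were made, so all of them are defined over a finitely generated ring $R$. We enlarge $R$ so that the hypotheses of Proposition 1.2 hold in every fibre. Formula (2.1) is compatible with base change, which proves the first assertion.

For $F+\lambda G$ we can use the same local extensions, since they are maps to $\mathbb P^4$. The only change is that $h_j$ increases by $\lambda G(x,Y)$. This adds $\lambda\psi(Y_j)$ to $\Phi_j$, and so adds $\lambda\Psi(k_0)$ to $\gamma$. ∎

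## 3. Non-vanishing for the general plane section

Let $\mathcal V$ be the variety of maps $\nu:\mathbb P^1\to\Pi$ of degree $5$, birational onto a six-nodal curve, together with a labelling of $\Sigma$. It is étale over an open subset of $\mathbb P^{17}$. Let $\mathcal P$ be the variety of pairs $(\nu,F)$ such that $F|_\Pi$ is an equation of the image of $\nu$.

Let $\ell$ be the linear form with $\ell(P_5)=\ell(P_6)=0$ and $\ell(P_2)=1$. It does not vanish at $P_1,P_3,P_4$. The divisor of $\nu^*\ell$ is $a_5+b_5+a_6+b_6+o$ for a point $o\in\mathbb P^1$.

**Lemma 3.1.** *On every component of $\mathcal V$, the map $\nu\mapsto(a_1,b_1,\dots,a_4,b_4,o)\in(\mathbb P^1)^9$ is dominant.*

*Proof.* Let $\Gamma'$ be the partial normalization of $\Gamma$ at $P_5$ and $P_6$. It is $\mathbb P^1$ with $a_m$ and $b_m$ identified for $m\le4$. By adjunction,
$$\omega_{\Gamma'}=\mathcal O(2)(-a_5-b_5-a_6-b_6)=\mathcal O(1)(o).$$
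Riemann–Roch gives $h^0(\omega_{\Gamma'}(-o))=3$. So the nine points determine $\nu$ up to $\mathrm{PGL}_3$. The fibres have dimension at most $8$, and $17-8=9$. ∎

**Proposition 3.2.** *At the generic point of any component $\mathcal P_0$ of $\mathcal P$, the curve $\Gamma$ is nondegenerate, and*
$$g_1\,c\,\Delta\,k_0\,(k_0-1)\,(k_0+1)\,\Psi(k_0)\neq0 .$$
*The natural map $\mathrm{GL}_5\times\mathcal P_0\to\mathbb P^{125}$ is dominant.*

*Proof.* Take $\nu$ general. Since the values $A(P_m)$ can be prescribed, we may choose
$$\alpha_1=\alpha_3=\alpha_4=y_1,\qquad\alpha_2=y_1+y_2,\qquad\alpha_5=\alpha_6=y_2 .$$
We take $\beta_m=e_my_2$ for $m=1,3,4$ and $\beta_m=-e_my_1$ for $m=2,5,6$. A section of $L$ with six zeros is zero, so $\Gamma$ is nondegenerate.

Let $(q_z)$ be the Lagrange basis of $H^0(L)$ for the six points over $P_2,P_5,P_6$. Let $\mu\in H^0(L)$ have value $1$ at $a_1$ and vanish at the other five points over $P_1,P_3,P_4$. Then
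$$s_{a_2}=(0,q_{a_2}),\qquad s_{b_2}=(0,q_{b_2}),\qquad s_{a_1}=\bigl(\mu,\,-\mu(a_2)q_{a_2}-\mu(b_2)q_{b_2}\bigr).$$
Hence $g_2=0$. Also $c=M_{b_2a_1}=-e_1q_{b_2}(a_1)\neq0$, because the five zeros of $q_{b_2}$ lie elsewhere. Thus $\Delta\ne0$ and $k_0=0$ at this point.

We have $q_{a_2}+q_{b_2}=\nu^*\ell$. The function $w=q_{b_2}/\nu^*\ell$ is the coordinate on $\mathbb P^1$ taking the values $0,1,\infty$ at $a_2,b_2,o$. By Lemma 3.1,
$$w(a_m)+w(b_m)\neq1\qquad(m=1,3).$$
The symmetry $M_{a_1z}=M_{za_1}$ gives $e_2\mu(z)=\sigma_ze_1q_z(a_1)$ for $z=a_2,b_2$. Therefore
$$\begin{aligned}
g_1=\beta_{b_1}(s_{a_1})&=-\frac{e_1^2}{e_2}\bigl(q_{b_2}(a_1)q_{b_2}(b_1)-q_{a_2}(a_1)q_{a_2}(b_1)\bigr)\\
&=-\frac{e_1^2}{e_2}\,\ell(P_1)^2\bigl(w(a_1)+w(b_1)-1\bigr)\ne0 .
\end{aligned}$$
Using $w^3+(1-w)^3=1-3w+3w^2$, we find
$$\begin{aligned}
\Psi(0)&=g_1^3\bigl(\psi(s_{b_2})+\psi(s_{a_2})\bigr)\\
&=3\,g_1^3e_3^3\,\ell(P_3)^3\bigl(w(b_3)-w(a_3)\bigr)\bigl(w(a_3)+w(b_3)-1\bigr)\neq0 .
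\end{aligned}$$
So $g_1,c,\Delta,k_0\pm1$ and $\Psi(k_0)$ are nonzero at this point, and hence generically. Exchanging the labels $1$ and $2$ permutes the components of $\mathcal P$. It follows that $g_2$, and with it $k_0$, is also generically nonzero.

Finally, the pairs $(X,\Gamma)$ coming from $\mathrm{GL}_5\times\mathcal P_0$ depend on $6+14+105=125$ parameters: the plane, the curve and the quintic. A nondegenerate $\Gamma$ is isolated in its fibre over $\mathbb P^{125}$, by the remark after (1.2). Hence the map is dominant. ∎

## 4. Rigid curves in the general quintic

We will use the embedding theorem of Cassels [Ca]. *If $K_0$ is a finitely generated field of characteristic zero and $D\subset K_0^*$ is finite, then for infinitely many primes $p$ there is an embedding $K_0\hookrightarrow\mathbb Q_p$ that sends $D$ into $\mathbb Z_p^*$.*

*Proof of Theorem A.*

**The open set.** Let $K'$ be the function field of a $\mathbb Q$-irreducible component of $\mathcal P$. Apply Proposition 2.1 to $F+\lambda G$ over $K'(\lambda)$, and call this quintic $F$ from now on. Its invariant $\gamma$ is nonzero, because the coefficient $\Psi(k_0)$ of $\lambda$ is nonzero.

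Enlarge $R$ so that $\gamma$, $k_0$ and $k_0\pm1$ are units. By Proposition 3.2, the map $\mathrm{GL}_5\times\operatorname{Spec}R_{\mathbb Q}\to\mathbb P^{125}$ is dominant. Let $U$ be a nonempty open subset of its image consisting of smooth quintics.

Fix $X\in U(\mathbb C)$. After a change of coordinates, $X$ comes from a homomorphism $R\to\mathbb C$. Suppose that a form $H$, not divisible by $F$, vanishes on all rigid rational curves of $X$.

Modify $H$ by a multiple of $F$ so that its order $\delta$ in $y$ is maximal. Its part $H_\delta(x;y)$ of degree $\delta$ in $y$ is then not divisible by $f$. So $H_\delta(\nu;y)$ is a nonzero binary form of degree $\delta$ in $y$, whose coefficients are sections of a power of $L$.

**Choice of $p$ and $k$.** Let $K_0\subset\mathbb C$ be generated by the image of $R$ and the coefficients of $H$. Cassels' theorem gives arbitrarily large primes $p$ and embeddings $K_0\hookrightarrow\mathbb Q_p$ such that:

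* $R$ and the coefficients of $H$ map into $\mathbb Z_p$;
* $H_\delta(\nu;y)$ is nonzero modulo $p$;
* each nonzero element among $k_0,k_0-1,\dots,k_0-\delta$ is a unit.

Take $p>\delta$. We distinguish two cases.

(i) If $k_0$ is not a nonnegative integer, let $k$ be its least nonnegative residue modulo $p$. Then $\max(\delta,1)<k\le p-2$.

(ii) Otherwise $k_0\geq2$. Take $p>k_0+1$ and put $k=k_0+p$.

In both cases $k\equiv k_0\pmod p$, $k\ne k_0$ and $k>\delta$.

**The double point.** Let $\mathcal O$ be the deformation ring over $\mathbb Z_p$ of the reduction of $\varphi_k$, as a map to $X$. It is the quotient of a power series ring over $\mathbb Z_p$ by as many equations as there are variables. By Proposition 1.2, its tangent space modulo $p$ has dimension one. The implicit function theorem gives
$$\mathcal O=\mathbb Z_p[[v]]/(E_1v+E_2v^2+\cdots),\qquad E_1\in p\mathbb Z_p,$$
where $v=0$ corresponds to $\varphi_k$ itself.

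Proposition 1.2 over $\mathbb Q_p$ shows that $E_1\ne0$. Proposition 2.1 over $\mathbb F_p$ shows that $E_2$ is a unit. By Weierstrass preparation,
$$\mathcal O=\mathbb Z_p[v]/\bigl(v(v-v_1)\bigr),\qquad0\ne v_1\in p\mathbb Z_p .$$
Let $\varphi'$ be the stable map over $\mathbb Z_p$ given by $v=v_1$. Its generic fibre is unramified and is a reduced isolated point of the moduli space.

**Irreducibility.** If (1.3) smooths a node modulo $p$, the smoothing parameter of that node in $\mathcal O$ is $v$ times a unit. So $\varphi'$ smooths that node. This accounts for every node in case (i), and for every node except the $p$-th in case (ii).

Suppose that in case (ii) the $p$-th node persists. The part of $\varphi'$ to its right is then a deformation of $\varphi_{k_0}$ over $\mathbb Z_p$. For $\varphi_{k_0}$, the argument above gives $E_1=0$ and $E_2$ a unit, so its only deformation over $\mathbb Z_p$ is $\varphi_{k_0}$ itself. This contradicts the smoothing of the $(p+1)$-st node.

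The generic fibre of $\varphi'$ is therefore a rigid rational curve of degree $5(k+2)$. Being isolated, it is defined over $\overline{K_0}$, and so it gives a rigid curve of the complex quintic $X$. Thus $H\circ\varphi'=0$.

**Density.** On the universal curve over $\mathcal O$, the coordinates $y$ vanish for $v=0$. Write $y=v\tilde Y$. The reduction of $\tilde Y$ modulo $(p,v)$ is a nonzero multiple of (1.3).

Divide the equation $H\circ\varphi'=0$ by $v_1^\delta$ and reduce modulo $p$. This gives $H_\delta(\nu;Y_j)=0$ for every $j$. For $i,j\le k$ we have
$$Y_i\wedge Y_j=c^2(i-j)\,s_{a_1}\wedge s_{b_1}.$$
By (1.1), the residue of $\theta(s_{a_1}\wedge s_{b_1})$ at $b_1$ is $-g_1\neq0$. Hence $Y_1,\dots,Y_{\delta+1}$ are nonzero and pairwise non-proportional over the function field of $\mathbb P^1_{\mathbb F_p}$. A nonzero binary form of degree $\delta$ cannot vanish on all of them. This contradiction proves the theorem. ∎

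## 5. Families of rational curves in the Dwork pencil

This section is independent of Sections 1–4 and has its own notation.

**Notation.** Put $z=x_4$ and $f=x_0^5+\dots+x_3^5$. Let $S=\{z=f=0\}$, a surface contained in every $X_t$. The part of lowest degree $r$ in $z$ of the rest of the equation of $X_t$ is
$$h(z)=-5t\,z\,x_0x_1x_2x_3\quad(t\ne0,\ r=1),\qquad h(z)=z^5\quad(t=0,\ r=5).$$
Put $m=(r+1)/2$.

Let $\ell\subset S$ be the line $\ell(u)=(1,-1,u,-u)$. For $\zeta^{10}=1$, define a reflection $\iota_\zeta$ by
$$(x_0,x_2)\mapsto(x_2/\zeta,\ \zeta x_0)\ \text{ if }\zeta^5=1,\qquad(x_0,x_3)\mapsto(-x_3/\zeta,\ -\zeta x_0)\ \text{ if }\zeta^5=-1,$$
leaving the other coordinates fixed. It preserves the equation of $X_t$, fixes the vector $\ell(\zeta)$, and carries $\ell$ to a different line.

A *tree* $T$ with *root* $\zeta_0$ is defined recursively. It consists of $\ell$ and at most two trees $T_i$ with roots $\zeta_i$, where the $\zeta_i$, including $\zeta_0$, are distinct tenth roots of unity. Each $\iota_{\zeta_i}T_i$ is attached to $\ell$ at $\ell(\zeta_i)$. We regard $T$ as an abstract nodal curve with an unramified map to $S$. Its *subtrees* are $T$ and the subtrees of the $T_i$. Its *double* is $C=T\cup\iota_{\zeta_0}T$, glued at the root.

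Each component of $C$ is $g\ell$, for a specified product $g$ of reflections. We use $g$ to transport coordinates from $\ell$, and give the component the sign $\det g$. The two branches at a node have the same parameter $u=\zeta$ and opposite signs. For $H\in H^0(C,L^5)$ and $z'\in H^0(C,L)$ put
$$\langle H,z'\rangle=\sum_g\det(g)\cdot[u^3]\,(Hz')|_{g\ell},$$
where $[u^3]$ denotes the coefficient of $u^3$.

**Lemma 5.1.** *The map $df:H^0(N_{C/\mathbb P^3})\to H^0(L^5)$ is injective, and this pairing identifies its cokernel with $H^0(L)^\vee$.*

*Proof.* The kernel is $H^0(N_{C/S})=H^0(\omega_C\otimes L^{-1})=0$. So the cokernel has dimension $\deg C+1=h^0(L)$.

On each component, a normal vector field $\mathbf n$ has coordinates $s=x_0+x_1$ and $s'=x_2+x_3$. They have at most simple poles at the nodes, and $df(\mathbf n)=5(s+u^4s')$.

The residue $\rho$ of $s$ at a node is a nonzero multiple of the first-order smoothing parameter of that node. Indeed, the polar part points along the other branch, so it satisfies $s+u^4s'=0$. The residue is the same on both branches, because the reflection exchanging them acts trivially on the smoothing parameter.

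The form $z's\,du/u^4$ is regular at infinity. The residue theorem therefore gives, on each component,
$$[u^3]\,\bigl(z'\,df(\mathbf n)\bigr)=-5\sum_{\text{nodes }\zeta}\rho_\zeta\,\zeta^{-4}z'(\zeta).\tag{5.1}$$
Summing with signs shows that $\langle df(\mathbf n),z'\rangle=0$.

Conversely, suppose that $z'$ pairs to zero with every $H$ and is nonzero on some component. Choose a cubic $Q(u)$ with three distinct roots among the tenth roots of unity, including the nodes of that component. Testing against $H=Q,uQ,u^2Q$, extended by zero, shows that $z'Q$ has the form $c_0+c_4u^4$. A nonzero polynomial of this form cannot vanish at three tenth roots of unity. ∎

For $z\in H^0(T,L)$, write $z=a_g+b_gu$ on $g\ell$, and set
$$W_T(z)=\sum_g\det(g)\,(4a_gb_g)^m .$$
We have $[u^3](zh(z))=-10t\,ab$ for $t\neq0$, and $[u^3](zh(z))=20a^3b^3$ for $t=0$. In both cases, the contribution of $T$ to $\langle h(z),z'\rangle$ is a nonzero constant times $dW_T(z)(z')$.

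Call $T$ *admissible with constant $\kappa$* if $W_T$ has a nondegenerate critical point $z^0$ on the hyperplane $z(\zeta_0)=\sqrt{\zeta_0}$, with value $\kappa$, such that $W_{T'}(z^0)\ne0$ for all subtrees $T'$. The sign of the square root does not matter, since $W_T$ is even.

**Proposition 5.2.** *The double of an admissible tree deforms in $X_t$ to a one-parameter family of irreducible rational curves. If admissible trees with a fixed root have infinitely many different constants, then the union of these families is Zariski dense.*

*Proof.* Put $\iota=\iota_{\zeta_0}$, and consider $\iota$-invariant deformations of $C$ in $\mathbb P^4$. After linearizing the action, they are parametrized by an invariant $\mathbf n\in H^0(N_{C/\mathbb P^3})$ and an invariant $z\in H^0(C,L)$. The latter is the same as a section on $T$.

Since $df$ is injective, the implicit function theorem eliminates $\mathbf n$ from the equation of $X_t$, with $\mathbf n=O(|z|^r)$. There remains an equation $E(z)=0$ with values in the invariant part of the cokernel. Its leading term is the class of $h(z)$.

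The reflection $\iota$ reverses the sign of the pairing. So the invariant part of the cokernel is dual to the anti-invariant sections $z'$, that is, to the sections on $T$ vanishing at the root. Thus $E$ consists of $\deg T$ equations in $\deg T+1$ unknowns. Their leading terms say that $z$ is a critical point of $W_T$ with $z(\zeta_0)$ fixed.

Substitute $z=\epsilon\tilde z$ with $\tilde z(\zeta_0)=\sqrt{\zeta_0}$, and divide by $\epsilon^r$. As $z^0$ is nondegenerate, we obtain a curve of solutions
$$z=\epsilon\bigl(z^0+O(\epsilon)\bigr),\qquad\mathbf n=\epsilon^r\bigl(\mathbf n^0+O(\epsilon)\bigr),\qquad df(\mathbf n^0)=-h(z^0).$$
Let $T'$ be a subtree with root $\zeta$. Sum (5.1) with signs over $T'$, taking $z'=z^0$. The residue $\rho$ of $\mathbf n^0$ at the root of $T'$ then satisfies
$$\rho\,z^0(\zeta)=c_t\,\zeta^4\,W_{T'}(z^0),\tag{5.2}$$
where $c_t\ne0$ depends only on $t$. By admissibility and symmetry, every node is smoothed for small $\epsilon\neq0$. We obtain a nonconstant family of unramified maps from $\mathbb P^1$, and each is birational onto its image.

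Now suppose that a form $H$, not identically zero on $X_t$, vanishes on all these curves. Near a general point of $\ell$, in the chart $x_0=1$, the functions $u=x_2$, $s$ and $z$ are coordinates on $X_t$. Expand $H=\sum c_{ij}(u)s^iz^j$, and give $s$ weight $r$ and $z$ weight $1$.

Let $s^0$ be the $s$-coordinate of $\mathbf n^0$ on $\ell$. The part of $H$ of lowest weight vanishes at $(s^0,z^0)$. Hence the rational function $s^0/(z^0)^r$ is a root of a fixed nonzero polynomial over $\mathbb C(u)$. By (5.2), its residue at $\zeta_0$ is $c_t\zeta_0^{4-m}\kappa$. So only finitely many constants $\kappa$ can occur. ∎

It remains to construct admissible trees. On $\ell$, put
$$v=\bigl(a+b,\ i(b-a)\bigr),\qquad e_\vartheta=(\cos\vartheta,\sin\vartheta).$$
Then $4ab=v\cdot v$ and $z(e^{2i\vartheta})=e^{i\vartheta}\,v\cdot e_\vartheta$. The tenth roots of unity correspond to the multiples of $18^\circ$.

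Suppose that admissible trees with constants $\kappa_i$ are attached at angles $\vartheta_i$. By homogeneity, eliminating their variables at their critical points replaces $W_T$ by
$$(v\cdot v)^m-\sum_i\kappa_i\,(v\cdot e_{\vartheta_i})^{2m}.\tag{5.3}$$
So $T$ is admissible with constant $\kappa\neq0$ whenever (5.3) has a nondegenerate critical point on $v\cdot e_{\vartheta_0}=1$, of value $\kappa$, at which every $v\cdot e_{\vartheta_i}$ is nonzero. This condition is invariant under rotation, so each construction below can be given any root. A single line is admissible with constant $1$.

*Proof of Theorem B.*

**The case $t=0$.** Suppose that a tree of $n$ lines has constant $1/n^2$. Attach it at angle $90^\circ$, and put the root at angle $0$. With $v=(1,y)$, the function (5.3) is
$$(1+y^2)^3-y^6/n^2 .$$
It has a nondegenerate critical point at $y^2=-n/(n+1)$, with value $1/(n+1)^2$. By induction there is an admissible tree of $n$ lines with constant $1/n^2$ for every $n\geq1$.

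**The case $t\ne0$.** Suppose that a tree has constant $\kappa$ with $|\kappa|\le1$. Attach it at angle $72^\circ$, attach a single line at angle $0$, and put the root at angle $36^\circ$. Write
$$e_{36^\circ}=Ae_{90^\circ}+Be_{72^\circ},\qquad A=-1.902\ldots,\quad B=2.618\ldots$$
Put $y=v\cdot e_{90^\circ}$ and $y'=v\cdot e_{72^\circ}$. The function (5.3) is $y^2-\kappa y'^2$, restricted to $Ay+By'=1$. Define $\kappa'$ by
$$1/\kappa'=A^2-B^2/\kappa .$$
Then $0<|\kappa'|\le|\kappa|/3$. The critical point is nondegenerate, has value $\kappa'$, and is given by $y=A\kappa'$, $y'=-B\kappa'/\kappa\neq0$. Moreover,
$$(v\cdot e_0)\cos72^\circ=y'-y\sin72^\circ=-\kappa'\,(B/\kappa+A\sin72^\circ)\ne0,$$
because $|B/\kappa|>|A|$. So the new tree is admissible. By induction there are admissible trees of $2n+1$ lines for all $n\geq0$, with pairwise distinct constants.

In both cases, Proposition 5.2 gives families of the stated degrees, and their union is Zariski dense. ∎
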